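\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Mass quantization for stochastic NLS]{Mass quantization for the stochastic $L^2$-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{35B44, 35Q55, 60H15}
\keywords{Blow-up, $L^2$-critical, mass quantization, multiplicative noise, virial identity}

\begin{abstract}
We prove the mass quantization conjecture of Merle and Rapha\"el for the focusing $L^2$-critical Schr\"odinger equation with conservative multiplicative noise. The result holds in every dimension and for $H^1$ data of any mass, without symmetry, finite variance, or an assumption on the blow-up rate. Almost surely, a solution that blows up concentrates at finitely many points, each carrying at least the mass of the ground state, and converges strongly in $L^2$ elsewhere. The mass density converges at the parabolic rate, and the energy, which is not conserved, grows at most logarithmically. The main tool is an a priori bound on the local momentum. It extends Banica's inequality, in $L^2$ in time, from the critical mass to every mass.
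\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
We study the stochastic nonlinear Schr\"odinger equation (SNLS)
\begin{equation}\label{SNLS}
 i\,dX+\Delta X\,dt+|X|^{\frac4d}X\,dt=-i\mu X\,dt+iX\,dW,\qquad X(0)=X_0\in H^1(\R^d),
\end{equation}
with $d\ge1$. Here $W=i\sum_{l}\phi_l(x)B_l(t)$ and $\mu=\frac12\sum_l\phi_l^2$, where the $\phi_l$ are real and the $B_l$ are independent real Brownian motions. Without noise, \eqref{SNLS} is the $L^2$-critical equation (NLS)
\begin{equation}\label{NLS}
 i\partial_tu+\Delta u+|u|^{\frac4d}u=0 .
\end{equation}
Let $Q$ be the ground state, that is, the positive radial solution of $\Delta Q-Q+Q^{1+4/d}=0$.

Solutions of \eqref{NLS} with mass below $\|Q\|_{L^2}^2$ are global and scatter \cite{W83,D15}. Above this level there are several kinds of blow-up, among them multi-point blow-up \cite{M90}, the Bourgain--Wang solutions \cite{BW97} and the log-log solutions \cite{MR05}. The \emph{mass quantization conjecture} of Merle and Rapha\"el \cite{MR05} gives a common description of all of them. It states that at the blow-up time the mass density converges to an $L^1$ function plus finitely many Dirac masses, each of weight at least $\|Q\|_{L^2}^2$, with strong $L^2$ convergence away from the singular points. Merle and Rapha\"el proved this near the ground state, under their spectral property. Kwak and Kwon \cite{KK26} treated radial solutions in dimensions $d\ge2$, with convergence outside a parabolic window. The conjecture for \eqref{NLS} was very recently proved in full by L.~Zhang \cite{Z26}.

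For \eqref{SNLS}, blow-up occurs with positive probability \cite{BD05}, and several particular regimes have been constructed. These are critical mass solutions \cite{SZ19}, log-log solutions \cite{FSZ20}, and the multi-bubble Bourgain--Wang solutions of R\"ockner, Su and Zhang \cite{RSZ21}. The last work was motivated by the conjecture and gives examples of it in the presence of noise. To our knowledge, no description of a general blow-up solution of \eqref{SNLS} was available.

The obstacle is the energy. The proof in \cite{Z26}, like the blow-up criteria in \cite{OT91,NE26}, rests on a localized virial identity whose main term is the \emph{conserved} energy. For \eqref{SNLS} the energy is a semimartingale, and its volatility consists of the local momenta
\begin{equation}\label{vol}
 \operatorname{Im}\int \overline X\,\na\phi_l\cdot\na X\,dx .
\end{equation}
The obvious bound for \eqref{vol} is $C\|\na X\|_{L^2}$. It does not help, because no upper bound on the blow-up rate is known. Stopping times do not help either, since the question concerns the explosion time itself. A priori, the energy could therefore oscillate without any bound as blow-up approaches. At the critical mass, Banica's inequality \cite{B04} bounds \eqref{vol} by the square root of the energy. That inequality comes from the variational characterization of $Q$, and it is false at larger mass.

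In this paper we find a substitute for Banica's inequality at arbitrary mass, and use it to prove the conjecture for \eqref{SNLS}.

\medskip
\noindent{\bf Notation.} Put $q=2+\frac4d$, $q'=\frac q{q-1}$ and $M=\|X_0\|_{L^2}^2$. For $u\in H^1$ we write
\[
 \rho=|u|^2,\qquad j=\operatorname{Im}(\bar u\na u),\qquad E(u)=\tfrac12\|\na u\|_{L^2}^2-\tfrac1q\|u\|_{L^q}^q,\qquad \rho(U)=\int_U\rho\,dx .
\]
Constants $C_0$ depend only on $d$. Constants $c,C>0$ may also depend on $M$ and on the $\phi_l$. The symbol $C_\omega$ denotes a finite constant that may depend on the sample point.

\subsection{Formulation of main results}
The number of modes may be finite or infinite. Our only hypothesis on the noise is
\begin{equation}\label{H}
 \sum_l\|\phi_l\|_{C_b^2(\R^d)}<\infty .
\end{equation}

\begin{definition}\label{def-sol}
A maximal $H^1$ solution of \eqref{SNLS} consists of a stopping time $\tau^*$ and an adapted process $X$ with paths in $C([0,\tau^*);H^1)\cap L^q_{\rm loc}([0,\tau^*);W^{1,q})$. It satisfies \eqref{SNLS} in $H^{-1}$ in the It\^o sense, and $\|X(t)\|_{H^1}$ is unbounded on $[0,\tau^*)$ whenever $\tau^*<\infty$.
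\end{definition}

Such a solution exists and is unique, for instance when there are finitely many smooth modes that are flat at spatial infinity. See \cite{BRZ16,RSZ21}, and also \cite{BD03}.

\begin{theorem}[Mass quantization for SNLS]\label{Thm-main}
Let $d\ge1$, assume \eqref{H}, and let $X$ be a maximal $H^1$ solution of \eqref{SNLS}. For almost every $\omega$ such that $T:=\tau^*(\omega)<\infty$, there are distinct points $x_1,\dots,x_K$ with $K\ge1$, numbers $m_k\ge\|Q\|_{L^2}^2$, and $X^*\in L^2$ with the following properties. Write $\delta(x)=\min_k|x-x_k|$.

$(i)$ {\rm Quantization.} As $t\to T$,
\begin{equation}\label{quant}
 |X(t)|^2dx\rightharpoonup\fm:=\sum_{k=1}^Km_k\delta_{x_k}+|X^*|^2dx
\end{equation}
against bounded continuous functions, and $X(t)\to X^*$ in $L^2(\{\delta\ge r\})$ for every $r>0$. In particular $K\|Q\|_{L^2}^2+\|X^*\|_{L^2}^2\le M$.

$(ii)$ {\rm Parabolic rate.} For $t$ close to $T$ and every bounded Lipschitz function $\vf$,
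\begin{equation}\label{W1}
 \Big|\int\vf\,|X(t)|^2dx-\int\vf\,d\fm\Big|\le C_\omega\sqrt{T-t}\,\|\na\vf\|_{L^\infty}.
\end{equation}
Moreover, for every $L\ge1$,
\begin{equation}\label{window}
 \int_{|x-x_k|\le L\sqrt{T-t}}|X(t)|^2dx\ge m_k-\frac{C_\omega}L,\qquad
 \limsup_{t\to T}\int_{\delta\ge L\sqrt{T-t}}|X(t)-X^*|^2dx\le\frac{C_\omega}L .
\end{equation}

$(iii)$ {\rm Energy.} For every $\gamma>\frac12$ we have $E(X(t))=O(|\log(T-t)|^\gamma)$ as $t\to T$.
\end{theorem}

\begin{remark}
$(a)$ Without noise, part $(i)$ is the theorem of \cite{Z26}. Our proof does not use that theorem.

$(b)$ The noise need not be small. Unlike in the constructions of \cite{SZ19,RSZ21}, it need not be flat at the singular points. The theorem concerns adapted solutions.

$(c)$ As in \cite{Z26}, quantization means $m_k\ge\|Q\|_{L^2}^2$. We do not prove that $m_k$ is a sum of masses of solitons. To our knowledge this is open even without noise.
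\end{remark}

The estimate behind Theorem \ref{Thm-main} is easiest to state for \eqref{NLS}.

\begin{theorem}[Momentum inequality at arbitrary mass]\label{Thm-mom}
Let $u$ be an $H^1$ solution of \eqref{NLS} with mass $M$ on an interval $I$ of length $\tau$, and let $I'$ be the middle half of $I$. For every bounded Lipschitz vector field $Y$,
\[
 \int_{I'}\Big|\int Y\cdot j\,dx\Big|^2dt\le C(d,M)\big(1+\tau E(u)_+\big)\big(\|Y\|_{L^\infty}^2+\tau\|\na Y\|_{L^\infty}^2\big).
\]
\end{theorem}

The right-hand side does not involve $\|\na u\|_{L^2}$. The left-hand side has exactly the form of the quadratic variation of the energy in \eqref{SNLS}.

\medskip
\noindent{\bf Sketch of proof.}
We use truncated parabolas, called \emph{wells}, as virial weights. Truncated weights go back to Ogawa and Tsutsumi \cite{OT91}. Zhang \cite{Z26} uses several fixed wells, placed at points selected by an extremal argument. Fixed wells control only what happens outside them, whereas \eqref{vol} sees every scale. We therefore let the wells move, and use them at all scales at once.
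\begin{enumerate}
\item[$(i)$] At each time and each scale $\ell$ we select wells by maximizing a score. The radius of a well grows exponentially with the mass it captures. This forces every selected well to be surrounded by an almost empty collar, and it keeps the wells of the next scale away from that collar.
\item[$(ii)$] A smoothed maximum of the score is almost convex in time. Its second derivative controls the kinetic energy outside the wells and the momentum of each well. The error from the collars is absorbed at the next scale.
\item[$(iii)$] With the weights $\ell^2$, the remaining errors are summable over all scales. The local momentum is then recovered from a telescoping sum.
\item[$(iv)$] This bounds the quadratic variation of the energy by the energy itself. The loop closes because Brownian motion grows sublinearly.
\end{enumerate}

Section \ref{S2} collects preliminaries. Section \ref{S3} treats a single scale. Section \ref{S4} sums over the scales and proves Theorem \ref{Thm-mom}. The energy is controlled in Section \ref{S5}, and Theorem \ref{Thm-main} is proved in Section \ref{S6}.

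\section{Preliminaries}\label{S2}

\subsection{Evolution identities}
For $u\in H^1$ and a real function $\vf$ put
\[
 J[\vf]=2\int\na\vf\cdot j\,dx,\qquad
 L[\vf]=4\int\na^2\vf(\na u,\na\bar u)\,dx-\frac4{d+2}\int\Delta\vf\,|u|^qdx-\int\Delta^2\vf\,\rho\,dx .
\]
Take $u=X(t)$. The mass is conserved, and on $[0,\tau^*)$ we have
\begin{align}
 &\frac d{dt}\int\vf\rho\,dx=J[\vf], && \vf\in C_b^2,\label{mass}\\
 &dJ[\vf]=L[\vf]\,dt+2\sum_l\Big(\int\na\vf\cdot\na\phi_l\,\rho\,dx\Big)dB_l, && \vf\in C_c^\infty,\label{vir}\\
 &dE=\frac12\sum_l\Big(\int|\na\phi_l|^2\rho\,dx\Big)dt+\frac12\sum_lJ[\phi_l]\,dB_l .\label{energy}
\end{align}
These are the standard consequences of It\^o's formula after mollification in $x$; see \cite{BD05,BRZ16}.

By \eqref{H}, $W$ is almost surely continuous with values in $C_b^2$. As in \cite{BRZ16}, the function $v=e^{-W}X$ satisfies $|v|=|X|$ and
\begin{equation}\label{resc}
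 i\partial_tv+\Delta v+|v|^{\frac4d}v=-2i\na\theta\cdot\na v+\big(|\na\theta|^2-i\Delta\theta\big)v,\qquad \theta=\sum_l\phi_lB_l .
\end{equation}
In particular \eqref{mass} is a pathwise identity, valid for all $\vf$ simultaneously.

\subsection{Three estimates}
Let $\zeta\ge0$ be Lipschitz and supported in a set $D$. Then
\begin{equation}\label{GN1}
 \int\zeta^2|u|^q\le C_0\,\rho(D)^{\frac2d}\int\big(\zeta^2|\na u|^2+|\na\zeta|^2\rho\big).
\end{equation}
For $d\ge3$ this follows from H\"older's inequality and the Sobolev inequality for $\zeta u$. For $d=2$ and $d=1$, apply the embeddings $\dot W^{1,1}\subset L^2$ and $\dot W^{1,1}\subset L^\infty$, respectively, to $\zeta\rho$.

Let $P$ be a cube and $u_P$ the mean of $u$ on $P$. The Gagliardo--Nirenberg--Poincar\'e inequality for $u-u_P$ gives
\begin{equation}\label{GN2}
 \int_P|u|^q\le C_0\,\rho(P)^{\frac2d}\int_P|\na u|^2+C_0|P|\,|u_P|^q .
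\end{equation}

The next lemma follows from Dodson's spacetime bound below the ground state \cite{D15}, the stability theory of \cite{TVZ08}, and a continuity argument.

\begin{lemma}\label{Lem-Dodson}
For $m<\|Q\|_{L^2}^2$ there are $\ve_m,C_m>0$ with the following property. Let $I$ be a compact interval, and let $w\in C(I;L^2)\cap L^q(I\times\R^d)$ solve $i\partial_tw+\Delta w+|w|^{4/d}w=e_1+e_2$. If $\sup_I\|w\|_{L^2}^2\le m$ and $\|e_1\|_{L^1L^2}+\|e_2\|_{L^{q'}_{t,x}}\le\ve_m$, then $\|w\|_{L^q(I\times\R^d)}\le C_m$.
\end{lemma}

\subsection{Parameters and the weight}
Fix $m_0=m_0(d)\in(0,1)$ so small that $2d\,C_0(2m_0)^{2/d}\le1$, where $C_0$ is the constant in \eqref{GN2}. Next fix $\ve>0$ and put
\[
 \Lambda=\ve^{-2},\qquad\alpha=\ve^{-1/d}.
\]
We take $\ve$ small, depending only on $d$ and $M$. In particular we require
\begin{equation}\label{small}
 8M\ve\le1,\qquad 10^4\ve\le m_0,\qquad 2^{-\alpha}\Lambda^{10}\le\tfrac12 .
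\end{equation}

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $h$ be smooth and concave, with $h(r)=r/4$ on $[0,3]$ and $h=1$ on $[5,\infty)$. Put
\[
 g=\chi h^\alpha,\qquad A(x)=\int_0^{|x|}2r\,(1-g(r))\,dr .
\]
Then $A=|x|^2$ for $|x|\le1$, and $A$ equals a constant $A_\infty\in[1,25]$ for $|x|\ge5$. With $r=|x|$ and $e=x/r$,
\[
 B:=2I-\na^2A=2gI+2rg'\,e\otimes e .
\]
Since $rh'\le h$, and $h\le\frac12$ on the support of $\chi'$, we have
\begin{equation}\label{B}
 B\ge2gI,\qquad \tr B\le C_0(\alpha g+2^{-\alpha}).
\end{equation}
The function $\psi=1-A/A_\infty$ is supported in $\{|x|\le5\}$ and satisfies
\begin{equation}\label{psi}
 0\le\psi\le1,\qquad\psi\ge1-|x|^2,\qquad 1-\psi\ge\tfrac1{100}\ \text{ for }|x|\ge\tfrac12 .
\end{equation}

\section{Adapted wells at one scale}\label{S3}

In this section $u\in H^1$ is a fixed function of mass $M$, and $\ell>0$.

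\subsection{Wells and scores}
Put $R_k=\ell\Lambda^k$ for $k=0,1,2,\dots$ A \emph{well of level $k$} at scale $\ell$ is a pair $w=(a,k)$ with
\[
 a\in R_k\Big(\frac\ve d\,\mathbb Z^d+\{0,\eta e_1,\dots,\eta e_d\}\Big).
\]
The number $\eta=\eta(d,M)\in(0,\frac\ve{10d})$ will be fixed in Section \ref{S4}. No constant in the present section depends on it.

With $R=R_k$, the \emph{ball}, the \emph{collar} and the \emph{weight} of $w$ are
\[
 B_w=B(a,5R),\qquad D_w=\{\tfrac34R\le|x-a|\le7R\},\qquad\Psi_w=A_\infty R^2\psi_w,
\]
where $\psi_w=\psi((\cdot-a)/R)$. The \emph{score} of $w$ is
\[
 s_w=A_\infty R^2\Big(\int\psi_w\rho\,dx-m_0-k\ve\Big).
\]
A \emph{configuration} is a finite, possibly empty, set $F$ of wells with disjoint balls. We put $\Psi_F=\sum_{w\in F}\Psi_w$ and $S_F=\sum_{w\in F}s_w$.

A well with $\rho(B_w)\ge m_0/2$ and $k\le M/\ve+1$ will be called \emph{heavy}. The balls of each level have bounded overlap, so there are at most $C$ heavy wells. Every well with $s_w\ge0$ is heavy. Hence $\bar S=\sup_FS_F$ is attained, and $0\le\bar S\le C\ell^2$. We call $F$ \emph{adapted} if
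\[
 S_F\ge\bar S-\ve\ell^2 .
\]

\begin{lemma}[Geometry of adapted configurations]\label{Lem-geo}
Let $F$ be adapted at scale $\ell$, let $w=(a,k)\in F$, and put $R=R_k$.

$(i)$ The well $w$ is heavy, so that $R\le C\ell$. More precisely,
\[
 \rho(B_w)\ge m_0+(k-1)\ve,\qquad\rho\big(\{\tfrac12R\le|x-a|\le30R\}\big)\le500\ve,\qquad\rho\big(B(a,\tfrac12R)\big)\ge\tfrac12m_0 .
\]

$(ii)$ If $w'=(a',k')\in F\setminus\{w\}$ and $k'\le k$, then $|a-a'|\ge25R$.

$(iii)$ If $x$ lies outside all the balls $B(a',6R_{k'})$ with $(a',k')\in F$, then $\rho(B(x,\ve\ell))\le2m_0$.

$(iv)$ If $F'$ is adapted at scale $\ell\Lambda^{-5}$, then no ball of $F'$ meets $D_w$.
\end{lemma}

\begin{proof}
Removing $w$ from $F$ raises the score by at most $\ve\ell^2$. Thus $s_w\ge-\ve\ell^2$, and so
\begin{equation}\label{low}
 \int\psi_w\rho\,dx\ge m_0+(k-1)\ve .
\end{equation}

We next prove the following claim, for every $x\in\R^d$ and $n\ge0$:
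\begin{equation}\label{promo}
 \rho(B(x,\ve R_n))\ge m_0+(n+3)\ve\ \Longrightarrow\ |x-a'|\le11R_{k'}\ \text{ for some }(a',k')\in F\text{ with }k'\ge n .
\end{equation}
Choose a well $\tilde w$ of level $n$ whose center is within $\ve R_n$ of $x$. On $B(x,\ve R_n)$ we have $\psi_{\tilde w}\ge1-4\ve^2$, so \eqref{small} gives $s_{\tilde w}\ge\frac52\ve R_n^2$. If the conclusion of \eqref{promo} fails, then $B_{\tilde w}$ is disjoint from the balls of all wells of $F$ of level at least $n$. The wells of lower level have total score at most $25M\Lambda^{-2}R_n^2\le\ve R_n^2$. Replacing them by $\tilde w$ raises the score by at least $\frac32\ve R_n^2>\ve\ell^2$. This contradiction proves \eqref{promo}.

$(i)$ We show by descending induction on the level that
\begin{equation}\label{up}
 \rho(B(a,30R))<m_0+(k+4)\ve .
\end{equation}
By \eqref{low} and \eqref{psi}, the bound \eqref{up} implies that the annulus $\{\frac12R\le|x-a|\le30R\}$ has mass at most $500\ve$.

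Suppose that \eqref{up} holds for all wells of $F$ of level greater than $k$, but fails for $w$. Since $30R\le\ve R_{k+1}$, we can apply \eqref{promo} with $n=k+1$. We obtain $w'=(a',k')\in F$ with $k'>k$ and $|a-a'|\le11R_{k'}$. Then $B_w\subset B(a',30R_{k'})\setminus B_{w'}$, so $\rho(B_w)\le500\ve$. This contradicts \eqref{low}. Thus \eqref{up} holds, and $(i)$ follows.

$(ii)$ Otherwise $B_{w'}\subset B(a,30R)\setminus B_w$, which contradicts $(i)$.

$(iii)$ Otherwise \eqref{promo} with $n=0$ gives $6R_{k'}\le|x-a'|\le11R_{k'}$ for some well of $F$. Then $B(x,\ve\ell)$ lies in the annulus of that well, which contradicts $(i)$.

$(iv)$ Let $w'=(a',k')\in F'$, and let $R'=\ell\Lambda^{k'-5}$ be its radius. Suppose that $B_{w'}$ meets $D_w$.

If $k'\le k+4$, then $10R'\le R/4$. Hence $B_{w'}$ lies in the annulus of $w$, which contradicts $(i)$.

If $k'\ge k+5$, put $n=k'-4>k$. Then $B_{w'}\subset B(a',\ve R_n)$, and $\rho(B_{w'})\ge m_0+(n+3)\ve$ by $(i)$ applied to $F'$. By \eqref{promo} there is $(a'',k'')\in F$ with $k''>k$ and $|a'-a''|\le11R_{k''}$. Therefore
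\[
 |a-a''|\le7R+5R'+11R_{k''}<25R_{k''},
\]
which contradicts $(ii)$.
\end{proof}

By $(i)$, the number of adapted configurations is at most some $N_0=N_0(d,M)$. Also, the Gagliardo--Nirenberg inequality gives $\rho(B(a,r))\le C(r\|\na u\|_{L^2})^{2d/(d+2)}$. Consequently,
\begin{equation}\label{empty}
 \text{if }\ \ell\|\na u\|_{L^2}\le c,\ \text{ then the only adapted configuration is }F=\emptyset .
\end{equation}

\subsection{The virial inequality}
For a configuration $F$ put
\[
 K_F=\int_{\R^d\setminus\bigcup_{w\in F}B_w}|\na u|^2dx,\qquad K_F^{\rm col}=\sum_{w\in F}\int_{D_w}|\na u|^2dx .
\]
Let $u_\ell$ be the function that equals $u_P$ on each cube $P$ of a grid of side $\ve\ell/d$. Let $C_1=C_1(d,M)$ be such that $14R_k\le C_1\ell$ for all heavy wells. Define
\[
 \beta_\ell=\ell^{-2}\iint_{|x-y|\le C_1\ell}|x-y|^2\rho(x)\rho(y)\,dxdy+\ell^2\|u_\ell\|_{L^q}^q .
\]

\begin{lemma}\label{Lem-vir}
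If $F$ is adapted at scale $\ell$, then
\[
 L[\Psi_F]\ge-16E(u)+K_F-2^{-\alpha}K_F^{\rm col}-C\ell^{-2}\beta_\ell .
\]
\end{lemma}

\begin{proof}
Define $B_F=B((x-a)/R)$ and $g_F=g(|x-a|/R)$ on each ball $B_w$. Outside the balls put $B_F=2I$ and $g_F=1$. Then $\na^2\Psi_F=B_F-2I$, and so
\begin{equation}\label{LPsi}
 L[\Psi_F]=-16E(u)+4\int B_F(\na u,\na\bar u)-\frac4{d+2}\int\tr B_F\,|u|^q-\int\Delta^2\Psi_F\,\rho .
\end{equation}
The second term is at least $8\int g_F|\na u|^2$. The last term is bounded by $C\ell^{-2}\sum_w\rho(D_w)$.

The balls $B(a,7R)$ are disjoint by Lemma \ref{Lem-geo}$(ii)$. Each collar $D_w$ lies at distance $R/4$ from $B(a,R/2)$, and this ball has mass at least $m_0/2$. Hence
\begin{equation}\label{collar}
 \sum_{w\in F}\rho(D_w)\le C\beta_\ell .
\end{equation}

It remains to bound the nonlinear term. The function $\tr B$ is nonnegative and has bounded second derivatives, so its square root is Lipschitz. Near a well $w$, apply \eqref{GN1} with $\zeta$ equal to $(\tr B_F)^{1/2}$ times a cutoff that equals $1$ on $B(a,6R)$ and vanishes outside $B(a,7R)$. This $\zeta$ is supported in $D_w$. By \eqref{B} and $\rho(D_w)\le500\ve$,
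\[
 \int_{B(a,6R)}\tr B_F\,|u|^q\le C_0\ve^{\frac2d}\int_{D_w}(\alpha g_F+2^{-\alpha})|\na u|^2+C\ell^{-2}\rho(D_w).
\]
Since $\alpha\ve^{2/d}=\ve^{1/d}$, we may assume that $C_0\alpha\ve^{2/d}\le\frac12$.

Cover the rest of $\R^d$ by those cubes of the grid that meet it. These cubes avoid the balls $B_w$. Each has mass at most $2m_0$, by Lemma \ref{Lem-geo}$(iii)$. By \eqref{GN2} and the choice of $m_0$, their contribution to $\int\tr B_F|u|^q$ is at most $K_F+C_0\|u_\ell\|_{L^q}^q$.

Insert these bounds in \eqref{LPsi}, and use \eqref{collar} together with $K_F\le\int g_F|\na u|^2$. This proves the lemma.
\end{proof}

The errors $\beta_\ell$ are summable over the scales.

\begin{lemma}\label{Lem-sum}
Let $\ell_i=\ell\Lambda^{-5i}$. Then $\sum_{i\ge0}\beta_{\ell_i}\le C$.
\end{lemma}

\begin{proof}
For fixed $x$ and $y$, the sum of $|x-y|^2\ell_i^{-2}$ over those $i$ with $|x-y|\le C_1\ell_i$ is at most $2C_1^2$. This bounds the first term.

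For the second term, let $u^\sharp$ be the Hardy--Littlewood maximal function of $u$. Then $|u_{\ell_i}|\le C\min\{u^\sharp,\ell_i^{-d/2}\}$. Summing two geometric series gives
\[
 \sum_i\ell_i^2\min\{u^\sharp,\ell_i^{-d/2}\}^q\le C(u^\sharp)^2 ,
\]
and $\|u^\sharp\|_{L^2}^2\le C_0M$.
\end{proof}

\section{The multi-scale functional}\label{S4}

\subsection{A smoothed maximum}
At scale $\ell$, let $G\in[\bar S-\ve\ell^2,\bar S)$ be the unique solution of
\begin{equation}\label{G}
 \sum_Fz_F^3=(\ve\ell^2)^3,\qquad z_F=(S_F-G)_+ .
\end{equation}
Only adapted configurations have $z_F>0$, and $|G|\le C\ell^2$. Define
\[
 \pi_F=\frac{z_F^2}{\sum_{F'}z_{F'}^2},\qquad\bar J=\sum_F\pi_FJ[\Psi_F],\qquad
 K=\sum_F\pi_FK_F,\qquad\Pi=\frac{2\sum_Fz_F\,(J[\Psi_F]-\bar J)^2}{\sum_Fz_F^2}.
\]
Let $F^*$ be a configuration of maximal score. Then
\[
 z_{F^*}\ge N_0^{-1/3}\ve\ell^2,\qquad \pi_{F^*}\ge N_0^{-1},\qquad K_{F^*}\le N_0K .
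\]

Take $w\in F^*$ and replace it by any of the $d+1$ wells of the same level attached to the same lattice point. By Lemma \ref{Lem-geo}$(ii)$ the result is again a configuration, and its score differs from $\bar S$ by at most $C\eta\ell^2$. We now fix $\eta$ so small that all these configurations satisfy $z_F\ge\frac12N_0^{-1/3}\ve\ell^2$.

\begin{lemma}\label{Lem-P}
For every $w\in F^*$ we have $\big|\int_{B_w}j\,dx\big|^2\le C\big(\Pi+K_{F^*}^{\rm col}\big)$.
\end{lemma}

\begin{proof}
Let $w$ have center $a$ and radius $R$, and let $a_0$ be the lattice point to which it is attached. Let $F$ and $F'$ be obtained from $F^*$ by moving $a$ to $a_0$ and to $a_0+\eta Re_m$, respectively. The choice of $\eta$ gives
\[
 |J[\Psi_F]-J[\Psi_{F'}]|^2\le C\ell^2\,\Pi .
\]
The field $\na(\Psi_F-\Psi_{F'})$ equals $-2\eta Re_m$ on $B(a,\frac34R)$. It is bounded by $C\ell$ on $D_w$ and vanishes elsewhere. Finally, $\int_{D_w}|j|\le(MK_{F^*}^{\rm col})^{1/2}$. Taking $m=1,\dots,d$ proves the lemma.
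\end{proof}

Now let $\ell_i=\ell\Lambda^{-5i}$, and write $G_i,K_i,\Pi_i,F_i^*$ for the objects above at scale $\ell_i$. By Lemma \ref{Lem-geo}$(iv)$,
\begin{equation}\label{nest}
 K_F^{\rm col}\le K_{i+1}\qquad\text{for every $F$ adapted at scale }\ell_i .
\end{equation}
Define
\[
 \cG_\ell=\sum_{i\ge0}\Lambda^{-10i}G_i,\qquad\cS_\ell=\sum_{i\ge0}\Lambda^{-10i}(K_i+\Pi_i).
\]
By \eqref{empty}, for large $i$ we have $G_i=-\ve\ell_i^2$, $K_i=\|\na u\|_{L^2}^2$ and $\Pi_i=0$. Both series therefore converge, and
\begin{equation}\label{Gbound}
 |\cG_\ell|\le C\ell^2 .
\end{equation}

\subsection{Control of the momentum}

\begin{proposition}\label{Prop-mom}
For every bounded Lipschitz vector field $Y$,
\begin{equation}\label{mom}
 \Big|\int Y\cdot j\,dx\Big|\le C\big(\|Y\|_{L^\infty}+\ell\|\na Y\|_{L^\infty}\big)\,\cS_\ell^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\Sigma_i=K_i+\Pi_i+K_{i+1}$, so that $\sum_i\ell_i^2\Sigma_i\le C\ell^2\cS_\ell$. Let $Z$ be a field that is constant on each ball of $F_i^*$. Each of these balls has mass at least $m_0/2$, so Lemma \ref{Lem-P} and \eqref{nest} give
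\begin{equation}\label{Z}
 \Big|\int Z\cdot j\,dx\Big|\le C\|Z\|_{L^2(\rho)}\,\Sigma_i^{1/2}.
\end{equation}

Let $Y_i$ equal the $\rho$-average of $Y$ on each ball of $F_i^*$, and equal $Y$ elsewhere. Then $Y_i=Y$ for large $i$, and
\[
 \|Y_i-Y\|_{L^2(\rho)}^2=\sum_{w\in F_i^*}\frac1{2\rho(B_w)}\iint_{B_w\times B_w}|Y(x)-Y(y)|^2\rho(x)\rho(y)\le C\|\na Y\|_{L^\infty}^2\,\ell_i^2\beta_{\ell_i}.
\]
Let $U_i$ be the union of the balls of $F_i^*$. By Lemma \ref{Lem-geo}$(iv)$, each ball of $F_{i+1}^*$ either lies in one ball of $F_i^*$ or is disjoint from $U_i$. Hence $1_{U_i}(Y_{i+1}-Y_i)$ is constant on each ball of $F_{i+1}^*$, and \eqref{Z} applies to it with the index $i+1$. Outside $U_i$ we use the Cauchy--Schwarz inequality and $K_{F_i^*}\le N_0K_i$. Together these give
\[
 \Big|\int(Y_{i+1}-Y_i)\cdot j\,dx\Big|\le C\|\na Y\|_{L^\infty}\,\ell_i\,(\beta_{\ell_i}+\beta_{\ell_{i+1}})^{1/2}(\Sigma_i+\Sigma_{i+1})^{1/2}.
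\]
By the Cauchy--Schwarz inequality and Lemma \ref{Lem-sum}, the sum over $i$ is at most $C\ell\|\na Y\|_{L^\infty}\cS_\ell^{1/2}$. The remaining term $\int Y_0\cdot j\,dx$ is bounded by \eqref{Z}.
\end{proof}

\subsection{Almost convexity in time}
From now on all functionals are evaluated at $u=X(t)$.

\begin{proposition}\label{Prop-conv}
Fix $\ell>0$. Almost surely $\cG_\ell$ is $C^1$ on $[0,\tau^*)$, and
\begin{equation}\label{conv}
 d\dot\cG_\ell=b_\ell\,dt+dN_\ell,\qquad b_\ell\ge\tfrac12\cS_\ell-17E_+-C\ell^{-2}.
\end{equation}
Here $N_\ell$ is a continuous martingale on $[0,\infty)$ with $N_\ell(0)=0$ and $d\langle N_\ell\rangle\le C\ell^2dt$. Without noise, $N_\ell=0$.
\end{proposition}

\begin{proof}
Stop the solution at the first time when $t\ge n$, or $\|X\|_{H^1}\ge n$, or $\rho(\{|x|\ge n\})\ge m_0/4$. These stopping times increase to $\tau^*$. Before the $n$-th of them, only a deterministic finite family of nonempty configurations can be adapted, at all the scales $\ell_i$ together. This follows from \eqref{empty} and Lemma \ref{Lem-geo}$(i)$. We may therefore treat the sums over $F$ as finite.

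Fix a scale $\ell_i$. By \eqref{mass}, $S_F$ is $C^1$ in time and $\dot S_F=J[\Psi_F]$. The implicit function theorem applied to \eqref{G} shows that $G_i$ is $C^1$, with $\dot G_i=\bar J$. The weights $\pi_F$ are then $C^1$ in time and adapted to the filtration. Since $\sum_F\dot\pi_F=0$ and $\sum_F\pi_F(J[\Psi_F]-\bar J)=0$,
\[
 \sum_F\dot\pi_FJ[\Psi_F]=\sum_F\dot\pi_F\,(J[\Psi_F]-\bar J)=\Pi_i .
\]
Hence \eqref{vir} gives
\[
 d\dot G_i=\Big(\sum_F\pi_FL[\Psi_F]+\Pi_i\Big)dt+2\sum_l\Big(\sum_F\pi_F\int\na\Psi_F\cdot\na\phi_l\,\rho\,dx\Big)dB_l .
\]
For adapted $F$ we have $|\na\Psi_F|\le C\ell_i$. So the stochastic integrand is bounded in $\ell^2(\mathbb N)$ by $C\ell_i$; we set it equal to zero after $\tau^*$. By Lemma \ref{Lem-vir} and \eqref{nest}, the drift is at least
\[
 -16E+K_i+\Pi_i-2^{-\alpha}K_{i+1}-C\ell_i^{-2}\beta_{\ell_i}.
\]
Multiply by $\Lambda^{-10i}=\ell_i^2/\ell^2$ and sum over $i$. By \eqref{small}, the terms $2^{-\alpha}K_{i+1}$ add up to at most $\frac12\cS_\ell$. By Lemma \ref{Lem-sum}, the last terms add up to at most $C\ell^{-2}$. This proves \eqref{conv}.
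\end{proof}

Let $I\subset[0,\tau^*)$ be an interval, and let $\vartheta\in C_c^2(I)$ satisfy $0\le\vartheta\le1$. Integrating \eqref{conv} against $\vartheta$ and using \eqref{Gbound}, we obtain the pathwise inequality
\begin{equation}\label{path}
 \int\vartheta\,\cS_\ell\,dt\le C\Big(\ell^2\|\vartheta''\|_{L^1}+\ell^{-2}|I|+\|\vartheta'\|_{L^1}\sup_I|N_\ell|+\int_IE_+\,dt\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm-mom}]
Take $\ell=\sqrt\tau$, and choose $\vartheta=1$ on $I'$ with $\|\vartheta''\|_{L^1}\le C_0/\tau$. Since $N_\ell=0$ and $E$ is conserved, \eqref{path} gives $\int_{I'}\cS_\ell\,dt\le C(1+\tau E_+)$. Now apply \eqref{mom}.
\end{proof}

\section{Control of the energy}\label{S5}

Let $\mathcal Z(t)=\frac14\sum_l\int_0^tJ[\phi_l]^2ds$ be the quadratic variation of the energy. By \eqref{mom} and \eqref{H},
\begin{equation}\label{Zdot}
 \dot{\mathcal Z}\le C\cS_\ell\qquad\text{for every }\ell\le1 .
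\end{equation}

We discard two null sets. First, Doob's inequality gives
\[
 \mathbb E\sum_{k\ge0}\sup_{t\le n}|N_{2^{-k}}(t)|^2\le Cn\qquad\text{for every }n .
\]
So, almost surely on $\{\tau^*<\infty\}$,
\begin{equation}\label{Nbound}
 \sup_{k\ge0}\ \sup_{t\le\tau^*}|N_{2^{-k}}(t)|\le C_\omega .
\end{equation}
Second, the martingale part of \eqref{energy} is a Brownian motion evaluated at the time $\mathcal Z(t)$, by the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY99}. The drift in \eqref{energy} is bounded. By the law of the iterated logarithm, almost surely on $\{\tau^*<\infty\}$ and for every $\gamma>\frac12$,
\begin{equation}\label{LIL}
 |E(X(t))|\le C_{\omega,\gamma}\,(1+\mathcal Z(t))^\gamma,\qquad t<\tau^* .
\end{equation}

For the rest of the paper we fix such a sample point, with $T=\tau^*<\infty$. Put
\[
 I_k=[T-4^{-k},\,T-4^{-k-1}].
\]

\begin{proposition}\label{Prop-energy}
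We have $\int_0^T|E(X(t))|\,dt<\infty$, and for all large $k$,
\begin{equation}\label{dyadic}
 \int_{I_k}\cS_{2^{-k}}\,dt\le C_\omega .
\end{equation}
Moreover, assertion $(iii)$ of Theorem \ref{Thm-main} holds.
\end{proposition}

\begin{proof}
Integrate \eqref{conv} twice, with $\ell=1$. For $t<T$,
\[
 \int_0^t(t-s)\,b_1\,ds=\cG_1(t)-\cG_1(0)-t\,\dot\cG_1(0)-\int_0^tN_1\,ds\le C_\omega .
\]
Using \eqref{Zdot}, and then \eqref{LIL} with $\gamma=\frac23$, we get
\[
 \int_0^t\mathcal Z\,ds=\int_0^t(t-s)\dot{\mathcal Z}\,ds\le C_\omega+C\int_0^t(t-s)E_+\,ds\le C_\omega+C_\omega\int_0^t\mathcal Z^{2/3}ds .
\]
All these integrals are finite, and the constants do not depend on $t$. Young's inequality therefore gives $\int_0^T\mathcal Z\,ds<\infty$. By \eqref{LIL}, $E$ is integrable on $[0,T)$.

Choose $\vartheta_k\in C_c^2(I_{k-1}\cup I_k\cup I_{k+1})$ with
\begin{equation}\label{bump}
 0\le\vartheta_k\le1,\qquad\vartheta_k=1\text{ on }I_k,\qquad|\vartheta_k'|\le C_04^k,\qquad|\vartheta_k''|\le C_016^k .
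\end{equation}
Apply \eqref{path} with $\vartheta=\vartheta_k$ and $\ell=2^{-k}$. By \eqref{Nbound} and the integrability of $E$, we obtain \eqref{dyadic}.

Finally, \eqref{Zdot} and \eqref{dyadic} give $\mathcal Z(t)=O(|\log(T-t)|)$. Then \eqref{LIL} proves $(iii)$.
\end{proof}

\section{Proof of mass quantization}\label{S6}

\subsection{Convergence of the mass density}
By \eqref{mom}, \eqref{dyadic} and the Cauchy--Schwarz inequality, for $\vf\in C_b^2$ and large $k$,
\begin{equation}\label{Jint}
 \int_{I_k}|J[\vf]|\,dt\le C_\omega\big(2^{-k}\|\na\vf\|_{L^\infty}+4^{-k}\|\na^2\vf\|_{L^\infty}\big).
\end{equation}
Let $t<t'<T$, with $t$ close to $T$, and let $\vf$ be bounded and Lipschitz. Mollify $\vf$ at the scale $\sqrt{T-t}$. Then apply \eqref{mass} to the mollified function and sum \eqref{Jint} over $k$. This gives
\begin{equation}\label{Cauchy}
 \Big|\int\vf\,(\rho(t')-\rho(t))\,dx\Big|\le C_\omega\sqrt{T-t}\,\|\na\vf\|_{L^\infty}.
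\end{equation}
Taking $\vf=\min\{1,(|x|/R-1)_+\}$ with $R$ large shows that the measures $\rho(t)\,dx$ are tight. By \eqref{Cauchy}, they converge against bounded continuous functions to a measure $\fm$ of mass $M$, and \eqref{W1} holds.

Let $x_1,\dots,x_K$ be the points where $\fm$ has an atom of mass at least $\|Q\|_{L^2}^2$, and put $m_k=\fm(\{x_k\})$. There are finitely many such points. We have not yet excluded $K=0$.

\subsection{Strong convergence at the other points}

\begin{proposition}\label{Prop-reg}
If $\fm(\{x_0\})<\|Q\|_{L^2}^2$, then $X(t)$ converges in $L^2$ on a neighborhood of $x_0$ as $t\to T$.
\end{proposition}

\begin{proof}
Let $m_1=m_1(d)\in(0,m_0/2)$ be a small constant, to be fixed in Step 2. We can find a rational point $y$, a rational $r>0$ with $|x_0-y|<r/8$, and a number $m<\|Q\|_{L^2}^2$, such that
\[
 \fm(\{|x-y|\le9r\})<m,\qquad\fm(\{\tfrac14r\le|x-y|\le9r\})<m_1 .
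\]
These sets are closed, so the same bounds hold for $\rho(t)$ on some interval $[t_0,T)$. To simplify the notation, take $y=0$. In this proof the constants may depend on $r$ and $m$.

\smallskip
\emph{Step 1: $\na X\in L^1(t_0,T;L^2(B(0,8r)))$.}
Put $\mathcal A=\{\frac12r\le|x|\le8r\}$. Let $k$ be large and $t\in I_k$. A ball of a configuration adapted at scale $2^{-k}$ has radius at most $C2^{-k}$ and mass at least $m_0/2$. It therefore cannot meet $\mathcal A$. Hence $\int_{\mathcal A}|\na X|^2\le\cS_{2^{-k}}$, and \eqref{dyadic} gives
\begin{equation}\label{ann}
 \int_{I_k}\int_{\mathcal A}|\na X|^2dxdt\le C_\omega .
\end{equation}

Let $\vf=r^2(A(x/r)-A_\infty)$. It belongs to a countable family of functions, so we may assume that \eqref{vir} holds for it. The stochastic integral in \eqref{vir} has a bounded integrand, so we may also assume that it is bounded on $[0,T)$.

Let $\zeta$ be a cutoff with $0\le\zeta\le1$ that equals $1$ on $B(0,r)$ and is supported in $B(0,2r)$. We have $\na^2\vf=2I$ on $B(0,r)$. Bounding the nonlinear terms on $\{r\le|x|\le5r\}$ by \eqref{GN1}, we find
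\[
 L[\vf]\ge16E(\zeta X)-C\Big(1+\int_{\mathcal A}|\na X|^2\Big).
\]
Since $\|\zeta X\|_{L^2}^2\le m<\|Q\|_{L^2}^2$, the sharp Gagliardo--Nirenberg inequality \cite{W83} gives $E(\zeta X)\ge c\|\na(\zeta X)\|_{L^2}^2$.

Integrate \eqref{vir} against the function $\vartheta_k$ from \eqref{bump}. By \eqref{Jint} and \eqref{ann},
\[
 \int_{I_k}\|\na X\|_{L^2(B(0,8r))}^2dt\le C_\omega+C\int|\vartheta_k'|\,|J[\vf]|\,dt\le C_\omega2^k .
\]
Thus $\int_{I_k}\|\na X\|_{L^2(B(0,8r))}dt\le C_\omega2^{-k/2}$, and this is summable in $k$.

In view of \eqref{resc}, it follows that for every smooth $\zeta$ supported in $B(0,8r)$,
\begin{equation}\label{cut}
 (i\partial_t+\Delta)(\zeta v)=-\zeta|v|^{\frac4d}v+f_\zeta,\qquad\|f_\zeta\|_{L^1(t_0,T;L^2)}\le C_\omega\|\zeta\|_{C^2_b}.
\end{equation}

\smallskip
\emph{Step 2: a spacetime bound on an annulus.}
We use the subdivision argument of \cite[Lemma 2.2]{Z26}. For $n\ge0$ and $t_1\in(t_0,T)$ put
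\[
 U_n=\{(1+2^{-n})r\le|x|\le(5-2^{-n})r\},\qquad y_n=\int_{t_0}^{t_1}\int_{U_n}|v|^qdxdt .
\]
For fixed $t_1$ the sequence $y_n$ is bounded. Choose cutoffs $0\le\zeta_n\le1$ that equal $1$ on $U_n$, are supported in $U_{n+1}$, and satisfy $\|\zeta_n\|_{C_b^2}\le C4^n$.

Divide $[t_0,t_1]$ into at most $1+m_1^{-q'/2}y_{n+1}+C_\omega4^n$ intervals $I$ on which
\[
 \int_I\int_{U_{n+1}}|v|^q\le m_1^{q'/2},\qquad\|f_{\zeta_n}\|_{L^1(I;L^2)}\le m_1^{1/2}.
\]
On each of them, \eqref{cut} and the Strichartz estimates give $\|\zeta_nv\|_{L^q(I\times\R^d)}\le C_0m_1^{1/2}$. Adding the $q$-th powers, we get
\[
 y_n\le C_0m_1^{(q-q')/2}y_{n+1}+C_\omega4^n .
\]
Fix $m_1$ so that $C_0m_1^{(q-q')/2}\le\frac18$. Iteration then gives $y_0\le C_\omega$, uniformly in $t_1$. Hence $v\in L^q((t_0,T)\times U_0)$, where $U_0=\{2r\le|x|\le4r\}$.

\smallskip
\emph{Step 3: conclusion.}
Let $0\le\zeta\le1$ equal $1$ on $B(0,2r)$ and be supported in $B(0,4r)$. Then $w=\zeta v$ has mass at most $m$, and
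\[
 i\partial_tw+\Delta w+|w|^{\frac4d}w=f_\zeta+(\zeta^{1+\frac4d}-\zeta)|v|^{\frac4d}v .
\]
By Steps 1 and 2, the right-hand side lies in $L^1L^2+L^{q'}_{t,x}$ on $(t_0,T)$. Its norm on $(t,T)$ is therefore small when $t$ is close to $T$. Lemma \ref{Lem-Dodson} gives $w\in L^q((t_0,T)\times\R^d)$. By Duhamel's formula and the Strichartz estimates, $w(t)$ converges in $L^2$ as $t\to T$. Since $X=e^Wv$ and $W$ is continuous at time $T$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-main}}
By Proposition \ref{Prop-reg} and tightness, there is $X^*\in L^2$ such that $X(t)\to X^*$ in $L^2$ outside every neighborhood of $\{x_1,\dots,x_K\}$. Hence $\fm$ has the form \eqref{quant}, and $X(t)\rightharpoonup X^*$ weakly in $L^2$.

Suppose that $K=0$. Then $\{X(t):0\le t<T\}$ is precompact in $L^2$. So $X(t)$ is the sum of a function that is bounded in $H^1$ and a function that is as small as we wish in $L^2$, uniformly in $t$. The Gagliardo--Nirenberg inequality then gives $\frac1q\|X\|_{L^q}^q\le\frac14\|\na X\|_{L^2}^2+C_\omega$, that is,
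\begin{equation}\label{coer}
 \|\na X(t)\|_{L^2}^2\le4E(X(t))+C_\omega .
\end{equation}
By Proposition \ref{Prop-energy}, $\mathcal Z(t)\le C\int_0^T\|\na X\|_{L^2}^2ds<\infty$. Hence $E$ is bounded, by \eqref{LIL}. Then \eqref{coer} shows that $X$ is bounded in $H^1$ on $[0,T)$, which contradicts maximality. Thus $K\ge1$, and $(i)$ is proved.

Estimate \eqref{W1} was proved above. Apply it to $\vf=(1-|x-x_k|/(L\sqrt{T-t}))_+$. This gives the first bound in \eqref{window}. Applying it to $\vf=\min\{1,\delta/(L\sqrt{T-t})\}$ gives
\[
 \int_{\delta\ge L\sqrt{T-t}}|X(t)|^2dx\le\|X^*\|_{L^2}^2+\frac{C_\omega}L .
\]
Expand $|X(t)-X^*|^2$ and use the weak convergence of $X(t)$. This yields the second bound in \eqref{window}, and so proves $(ii)$. Assertion $(iii)$ is contained in Proposition \ref{Prop-energy}. \hfill$\square$

\end{document}
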